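\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cA}{\mathscr A}
\newcommand{\cR}{\mathscr R}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}

\title[Zeta functions of Shimura varieties]{The Hasse--Weil conjecture for Shimura varieties with generic coefficients}
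\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Langlands and Rapoport [LR] formulated their conjecture on points modulo $p$ with an analytic aim: the zeta function of a Shimura variety should continue to the whole plane and satisfy a functional equation. The plan has two halves. One writes the zeta function in terms of automorphic $L$-functions, and then one continues these.

The first half has advanced a long way ([Ko], [Ki], [KSZ]). The second has not. The $L$-functions in question have degree $2^g$ for the Siegel variety of genus $g$, degree $2^d$ for a Hilbert modular variety of dimension $d$, and degree $\binom{p+q}{p}$ for $\mathrm U(p,q)$. The known analytic methods reach them only in low rank, or when they are close to standard $L$-functions.

In this paper we prove the continuation and the functional equation in every rank and at every level, for all coefficient systems outside finitely many hyperplanes.

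Let $(G,X)$ be a Shimura datum of abelian type with reflex field $E$. We assume:
\begin{itemize}
\item[(1.a)] The identity component of the centre $Z$ of $G$ has the same split rank over $\QQ$ and over $\RR$.
\item[(1.b)] There is a central isogeny $C_{\rm der}\to G_{\rm der}$ with $C=\prod_k\Res_{F_k/\QQ}C_k$. Here $F_k$ is totally real, and $C_k$ is a non-commutative inner form of a quasi-split symplectic or special orthogonal group, or of a quasi-split unitary group for a totally imaginary quadratic extension of $F_k$.
\end{itemize}
Condition (1.a) is the usual one under which all representations of $G$ define local systems. Condition (1.b) excludes only spin and half-spin coverings in factors of type $B$ and $D^{\RR}$. Both hold for all PEL data, for the orthogonal Shimura varieties over totally real fields, and for all adjoint data of abelian type. No compactness is assumed.

Let $n$ be the semisimple rank of $G$ and $\rho$ the half sum of the positive roots.

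\begin{defn}\label{generic}
An irreducible representation $\xi$ of $G_\CC$ with highest weight $\lambda$ is \emph{generic} if $\lambda$ is regular and $\langle\lambda+\rho,\beta\rangle\ne0$ for every nonzero $\beta$ that is a sum of at most $2n$ coroots.
\end{defn}

The generic weights have density one among the dominant weights. In specific cases fewer hyperplanes need to be removed (\S6).

Let $K\subset G(\mathbb A_f)$ be a neat compact open subgroup, $S=\Sh_K(G,X)$ and $d=\dim S$. An isomorphism $\iota:\Ql\to\CC$ turns $\xi$ into an $\ell$-adic sheaf $V_\xi$ on $S$. Put
\[
e_\iota=\sum_j(-1)^j\,[H^j_c(S_{\overline\QQ},V_\xi)]
\]
in the Grothendieck group of representations of $\Gamma_E=\Gal(\overline\QQ/E)$. The zeta function $Z(s)=\prod_vZ_v(s)$ is the $L$-function of $e_\iota$. At a finite place its factor is formed from the Weil--Deligne representations of the irreducible constituents. At an infinite place it is formed by Serre's recipe [Se] from the Hodge--Tate numbers and the trace of complex conjugation, weight by weight. For almost all $v$, with $\kappa_m$ the extension of degree $m$ of the residue field,
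\begin{equation}\label{count}
\log Z_v(s)=\sum_{m\ge1}\frac{q_v^{-ms}}{m}\sum_{x\in S(\kappa_m)}\iota\operatorname{tr}(\Fr_x\mid V_{\xi}).
\end{equation}
The inner sum is the weighted point count that the conjecture of [LR] was designed to evaluate.

For a CM field $F$, let $\cA(F)$ be the set of regular algebraic, polarizable, cuspidal automorphic representations $\Pi$ of the groups $\GL_m(\mathbb A_F)$. Let $r_\iota(\Pi)$ be the Galois representation of $\Pi$.

\begin{thm}\label{main}
Let $\xi$ be generic. There are finitely many CM fields $E_i\supset E$, representations $\Pi_i\in\cA(E_i)$ and integers $n_i$ such that, for every $\ell$ and $\iota$,
\[
e_\iota=\sum_in_i\,[\Ind_{\Gamma_{E_i}}^{\Gamma_E}r_\iota(\Pi_i)].
\]
All local factors of $Z(s)$ are independent of $\iota$, and
\[
Z(s)=\prod_iL(s,\Pi_i)^{n_i}
\]
is a product of integral powers of complete standard $L$-functions. It is meromorphic on $\CC$ and satisfies
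\[
Z(s)=\varepsilon(s)Z^\vee(1-s).
\]
Here $\varepsilon(s)$ is an exponential function, and $Z^\vee$ belongs to the dual class $\sum(-1)^j[H^j(S_{\overline\QQ},V_{\xi}^\vee)(d)]$.

The same statements hold for the multiplicity space in $e_\iota$ of each irreducible module of the Hecke algebra of level $K$.
\end{thm}

This comes from a theorem on the individual constituents. A representation is \emph{strongly irreducible} if it is irreducible on every open subgroup. We call an irreducible representation $W$ of $\Gamma_E$ \emph{potentially automorphic} if there is an imaginary CM field $L'\supset E$, Galois over $\QQ$, such that $W|\Gamma_{L'}$ is a direct sum of strongly irreducible representations $r_\iota(\Pi)$ with $\Pi\in\cA(L')$.

\begin{thm}\label{pot}
Let $\xi$ be generic. For $\ell$ in a set of positive density and every $\iota$, each irreducible subquotient of each $H^j_c(S_{\overline\QQ},V_\xi)$ is potentially automorphic. Its $L$-function is meromorphic on $\CC$ and satisfies the functional equation.
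\end{thm}

Earlier continuation theorems for zeta functions of Shimura varieties concern cases in which the $L$-functions are analytically accessible. Examples are Shimura curves, Hilbert modular varieties of small dimension (see [BL]) and Picard modular surfaces [LRa]. In high rank the closest results concern single forms. Tensor products of elliptic modular forms with well separated weights are treated in [BLGGT]. Kret and Shin treat spin and half-spin $L$-functions in sufficiently regular weight, for representations with a Steinberg component ([KS1], [KS2]). A zeta function involves all forms of a given level, including the endoscopic ones and those with small monodromy, as well as the boundary. No local hypothesis can therefore be imposed.

As in those papers, the last step is the potential automorphy theorem of [BLGGT], and our choice of $\ell$ follows Patrikis and Taylor [PT]. The work lies in checking its hypotheses for an unknown constituent of the cohomology. We do not determine that constituent.

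Instead we use the congruence relation to compare it with the Galois representations attached to the standard transfer. A generic weight then forces it to be minuscule for its own monodromy group, with distinct Hodge--Tate numbers. The use of congruence relations to control monodromy groups is inspired by Nekov\'a\v r [Ne]. Conjugate self-duality of constituents was studied by Johansson and Thorne [JT], starting from the conjectures of Arthur and Kottwitz. We also need its sign. We obtain it by showing that complex conjugation acts on the monodromy Lie algebra as a split involution. For this we apply the numerical coincidence of the Taylor--Wiles method to that Lie algebra, using a vanishing theorem of Thorne [Th].

Two inputs are recent preprints. One is the congruence relation for data of abelian type [DHKZ]. The other is the twisted weighted fundamental lemma [HD], which removes the hypothesis from Shin's weak transfer [Sh]. The point counting formula of [KSZ] is used only to pass from one $\ell$ to all.

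Several things are not proved here. The constant sheaf is not generic when $n>0$, and \S6 shows why the method cannot include it in general. The data excluded by (1.b) and those not of abelian type remain open. We obtain meromorphy, without control of the poles in the critical strip.

In \S2 we collect the automorphic input. In \S3 we study the monodromy group and complex conjugation. Section 4 treats the interior cohomology. Section 5 treats the boundary and completes the proofs, and \S6 gives two examples.

Throughout, a CM field may be totally real, and $F^+$ is the maximal totally real subfield of $F$. We use the terminology of [BLGGT, \S2.1]. The representations $r_\iota(\Pi)$ are semisimple, totally odd polarizable, and de Rham with distinct Hodge--Tate numbers. They are pure and compatible with the local Langlands correspondence at all finite places ([BLGGT, Theorem 2.1.1], [Ca]). We shift $L(s,\Pi)$ so that it equals $L(s,r_\iota(\Pi))$. By (1.a), and because $G_{{\rm ad},\RR}$ is an inner form of a compact group, the quasi-split inner form of $G$ splits over a CM field. In particular $E$ is a CM field.

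\section{Hecke eigenvalues and Galois representations}

In \S\S2--4 we assume $n>0$. Let $\Phi$ be the absolute root system of $G$. Let $\Omega$ be the Weyl orbit of the minuscule coweight of $G_{\rm ad}$ defined by $X$. A \emph{$\mu$-orbit} is a set $a\Omega$ with $a\in\operatorname{Aut}(\Phi)$. A weight of $\Phi$ has \emph{type $\lambda$} if it equals $b(\lambda+\rho)$ with $b\in\operatorname{Aut}(\Phi)$. Since $-1\in\operatorname{Aut}(\Phi)$, these notions do not depend on the usual sign conventions.

\begin{lem}\label{weights}
Let $\xi$ be generic.
\begin{itemize}
\item[(2.a)] If $\zeta$ has type $\lambda$, if $\nu,\nu',\nu''$ lie in one $\mu$-orbit, and if $\langle\zeta,\nu+\nu'-2\nu''\rangle=0$, then $\nu=\nu'=\nu''$. In particular $\zeta$ is injective on each $\mu$-orbit.
\item[(2.b)] In an even orthogonal factor of $C_\CC$, no standard coordinate of $\lambda+\rho$ vanishes.
\end{itemize}
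\end{lem}

\begin{proof}
An element of the Weyl group is a product of at most $n$ reflections. A reflection changes a minuscule coweight by at most one coroot. So $\nu+\nu'-2\nu''$ is a sum of at most $2n$ coroots, and it vanishes by genericity. The three coweights have the same length, hence are equal. For (2.b), note that $2e_i=(e_i+e_j)+(e_i-e_j)$ is a sum of two coroots.
\end{proof}

Until the end of \S4 we use only (2.a), (2.b) and the regularity of $\lambda$.

Let $H^j_!$ be the image of $H^j_c(S_{\overline\QQ},V_\xi)$ in $H^j(S_{\overline\QQ},V_\xi)$. Its Hecke eigensystems come from discrete automorphic representations $\pi$ with $\pi_\infty$ cohomological for $\xi$. As $\lambda$ is regular, $\pi_\infty$ lies in the discrete series [VZ], and so $\pi$ is cuspidal [Wa]. Only finitely many $\pi$ occur at level $K$, and they do not depend on $\iota$. We fix one. Let $H^j_![\pi]$ be the corresponding eigenspace of the unramified Hecke operators. It is stable under $\Gamma_E$.

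The factors of $C_{\overline\QQ}$ are indexed by the embeddings $\sigma:F_k\to\overline\QQ$, for all $k$. The dual group of such a factor has a standard representation, of dimension $N_\sigma$. Let $D_\sigma\subset\GL_{N_\sigma}$ be the torus generated by its diagonal maximal torus and the scalars, and put $D=\prod D_\sigma$. The torus
\[
\overline D=\prod_\sigma D_\sigma/\mathbb G_m
\]
is a maximal torus of the adjoint dual group of $G$. Its characters form the coroot lattice of $\Phi$, and its cocharacters form the weight lattice.

\begin{prop}\label{standard}
There are imaginary CM fields $F'_k\supset F_k$ and finite sets $\cA_k\subset\cA(F'_k)$ with the following property. Let $L$ be a Galois CM field that contains all $F'_k$ and splits the quasi-split inner form of $G$. Extend each $\sigma:F_k\to L$ to $F'_k$. Let $R_\sigma$ be the representation of $\Gamma_L$ obtained from $\bigoplus_{\Pi\in\cA_k}r_\iota(\Pi)$ by restriction along $\sigma$. Then:
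\begin{itemize}
\item[(i)] For almost all $p$ that split completely in $L$, and all $v\mid p$, there is $x\in D$ such that each $x_\sigma$ has the characteristic polynomial of $R_\sigma(\Fr_v)$. Up to $\operatorname{Aut}(\Phi)$, its image in $\overline D$ is that of the Satake parameter of $\pi_p$.
\item[(ii)] Let $\tau:L\to\Ql$. Let $h$ be a cocharacter of $D$ such that the weights of each $h_\sigma$ are the $\tau$-Hodge--Tate numbers of $R_\sigma$. Then the image of $h$ in $X_*(\overline D)$ has type $\lambda$.
\end{itemize}
\end{prop}

\begin{proof}
By [LS], the pullback of $\pi$ to $C_{\rm der}(\mathbb A)$ contains a cuspidal representation, and this occurs in the restriction of a cuspidal representation $\bigotimes\pi_k$ of $C(\mathbb A)$. At almost all split primes, the Satake parameters of $\pi$ and $\bigotimes\pi_k$ have the same image in $\overline D$. The infinitesimal characters agree on the derived groups, and the $\pi_{k,\infty}$ are discrete series.

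Let $\tilde F_k$ be the quadratic extension defining $C_k$ in the unitary case, and $F_k$ otherwise. We use the weak transfer theorem ([Sh], with [HD]). It gives an isobaric sum $\Psi_k$ of unitary discrete automorphic representations of general linear groups over $\tilde F_k$. The Satake parameters of $\Psi_k$ at almost all places, and its infinitesimal characters, are the standard transfers of those of $\pi_k$.

At each embedding of $\tilde F_k$, the entries of the infinitesimal character of $\Psi_k$ lie in one class of $\frac12\ZZ/\ZZ$, and this class is the same for all embeddings. By (2.b) and the regularity of $\lambda$, any two entries differ by at least $2$. The description of the residual spectrum of $\GL_m$ [MW] then shows that all summands of $\Psi_k$ are cuspidal.

Conjugate duality fixes $\Psi_k$, so it permutes the summands. A unitary representation with real infinitesimal character has the same infinitesimal character as its conjugate dual. The entries being distinct, each summand is fixed. After one common twist by a power of $|\det|^{1/2}$, and the normalization built into $r_\iota$, the summands therefore give elements of $\cA(\tilde F_k)$.

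In the unitary case put $F'_k=\tilde F_k$. Otherwise make a base change to a totally imaginary quadratic extension $F'_k$ over which the summands stay cuspidal. This defines $\cA_k$. The Frobenius classes of $R_\sigma$ are scalar multiples of the standard images of the Satake parameters, which proves (i).

Up to sign and translation, the $\tau$-Hodge--Tate numbers of $R_\sigma$ are the entries of the standard image of the infinitesimal character of $\pi_k$ at $\iota\tau\sigma$. These entries determine a cocharacter of $D_\sigma/\mathbb G_m$ up to a permutation in the unitary case, and up to a signed permutation otherwise. Moreover $\sigma\mapsto\iota\tau\sigma$ permutes the embeddings of $F_k$. All these operations are automorphisms of $\Phi$, which proves (ii).
\end{proof}

\begin{lem}\label{congruence}
Suppose that $\ell$ does not divide $|\pi_0(Z)|$. For almost all $p$ that split completely in $L$, and all $v\mid p$, every eigenvalue of $\Fr_v$ on $H^j_![\pi]$ has the form $p^{d/2}\nu(t_p)$. Here $t_p$ is the Satake parameter of $\pi_p$, and $\nu$ lies in the Weyl orbit of the Hodge cocharacter (or of its inverse, according to conventions).
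\end{lem}

\begin{proof}
We may assume that $p\ne\ell$, that $G_{\QQ_p}$ is split, and that $K=K_pK^p$ with $K_p$ hyperspecial. Let $P$ be the result of substituting $\Fr_v$ in the Hecke polynomial. On $\pi_p$ the roots of that polynomial are the numbers in the statement. By [DHKZ, \S1.4], $P$ annihilates $H^*(\Sh_{K',\overline\QQ},\Lambda)$ for every $\ZZ/\ell^t$-algebra $\Lambda$ containing $\sqrt p$ and every $K'=K_pK'^p$ with $K'^p$ sufficiently small.

Choose a $K$-stable lattice in $\iota^{-1}\xi$ over a ring of $\ell$-adic integers containing $\sqrt p$. Let $V_t$ be the resulting sheaf modulo $\ell^t$. It becomes constant on $\Sh_{K'}$ for a small normal subgroup $K'=K_pK'^p$ of $K$. The Hochschild--Serre spectral sequence of $\Sh_{K'}\to S$ is equivariant for the Galois group and for the Hecke algebra at $p$. Hence $P^{j+1}$ annihilates $H^j(S_{\overline\QQ},V_t)$. The exponent does not depend on $t$, so $P$ is nilpotent on $H^j(S_{\overline\QQ},V_\xi)$.
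\end{proof}

\section{The monodromy group}

Call a set of primes \emph{thick} if, for some Galois CM field $M$, it contains all but a density zero subset of the primes whose Frobenius in $\Gal(M/\QQ)$ is complex conjugation. A thick set contains a set of positive density. A finite intersection of thick sets is thick.

The compatible systems attached to the finitely many $\Pi\in\bigcup\cA_k$ can be realized over the completions of one number field [BLGGT, Lemma 5.3.1]. Induce them to $\Gamma_\QQ$, restrict scalars to $\QQ_\ell$, and add them. The result is a semisimple compatible system $(\cR_\ell)$ of $\Gamma_\QQ$ with rational characteristic polynomials. Over $\Ql$ it is a sum of the representations $\Ind r_{\iota'}(\Pi)$, where all $\iota'$ occur.

Let $H$ be the Zariski closure of $\Gamma_\QQ$ in $\GL(\cR_\ell)$, and let $\fs$ be the Lie algebra over $\Ql$ of the derived group of $H^\circ$. Conjugation defines
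\[
\phi:\Gamma_\QQ\to\operatorname{Aut}(\fs).
\]
By a theorem of Serre, the kernel of $\Gamma_\QQ\to H/H^\circ$ does not depend on $\ell$ (see [BLGGT, Lemma 5.3.1]). Choose a Galois number field $L_1$ that contains its fixed field, the fields $F'_k$, and the splitting field of the quasi-split inner form of $G$. From now on $L$ is the maximal CM subfield of $L_1$. It is imaginary and independent of $\ell$, and \S2 applies to it.

For $\ell$ in a thick set the following hold.
\begin{itemize}
\item[(3.a)] $\ell\ge5$, the field $L_1$ is unramified at $\ell$, and $\cR_\ell$ is crystalline at $\ell$.
\item[(3.b)] $r_\iota(\Pi)$ is irreducible for all $\iota$ and all $\Pi\in\bigcup\cA_k$.
\item[(3.c)] The simply connected cover of $(H^\circ)_{\rm ad}$ extends to a semisimple group scheme $\mathscr H$ over $\ZZ_\ell$. The image of $\Gamma_{L_1}$ in $(H^\circ)_{\rm ad}(\QQ_\ell)$ contains that of $\mathscr H(\ZZ_\ell)$.
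\end{itemize}
Indeed (3.a) excludes finitely many primes, (3.b) is [PT, Theorem 1.7], and (3.c) holds for a set of density one by [La, Theorem 3.17]. We fix such an $\ell$.

An involution $\theta$ of a semisimple Lie algebra $\mathfrak g$ is \emph{split} if it acts as $-1$ on some Cartan subalgebra. We recall Cartan's inequality
\begin{equation}\label{cartan}
\dim\mathfrak g^\theta\ge\tfrac12(\dim\mathfrak g-\rk\mathfrak g),
\end{equation}
in which equality holds exactly when $\theta$ is split. A split involution preserves each simple ideal and is split on it.

\begin{thm}\label{odd}
For every complex conjugation $c\in\Gamma_\QQ$, the involution $\phi(c)$ of $\fs$ is split.
\end{thm}

\begin{proof}
Let $r=r_{\iota'}(\Pi)$ with $\Pi\in\cA_k$, and put $F=F'_k$ and $m=\dim r$.

We first show that $r$ is irreducible on $\Gamma_{F(\zeta_{\ell^\infty})}$. Let $J'\subset J$ be the Zariski closures of the images of this group and of $\Gamma_F$. By (3.a), $L_1$ and $F(\zeta_{\ell^\infty})$ are linearly disjoint over $F$. So the commutative reductive group $J/J'$ is connected, hence a torus. A character $\chi$ of it that occurs in $\End_{J'}(r)$ satisfies $r\cong r\otimes\chi$. Then $\chi^m=1$, so $\chi=1$. Thus $\End_{J'}(r)$ consists of scalars, and the semisimple representation $r|J'$ is irreducible.

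For each $c$, the totally odd polarization of $r$ is a nondegenerate symmetric form for which $r(c\gamma c)$ is a scalar multiple of the inverse adjoint of $r(\gamma)$. It extends $\ad r=\End(r)$ to a representation of $\Gamma_{F^+}$, on which $c$ acts by $Y\mapsto-Y^*$. By the irreducibility just shown, [Th, Theorem 1] gives
\[
H^1_f(F^+,\ad r)=0 .
\]

For a de Rham representation $A$ of $\Gamma_{F^+}$, unramified almost everywhere, Poitou--Tate duality [FPR, II.2.2] gives
\begin{equation}\label{euler}
h^1_f(A)-h^0(A)-h^1_f(A^\vee(1))+h^0(A^\vee(1))=\delta(A),
\end{equation}
where
\[
\delta(A)=\sum_{v\mid\ell}\dim_{\Ql}D_{\rm dR}(A_v)/\mathrm{Fil}^0-\sum_{v\mid\infty}\dim A^{c_v}.
\]
Take $A=\ad r$. Both sums in $\delta(A)$ equal $[F^+:\QQ]\,m(m-1)/2$. For the first this is because the Hodge--Tate numbers are distinct, and for the second because the forms are symmetric. Also $h^0(A)=0$, since $c$ acts as $-1$ on the scalars, and $h^0(A^\vee(1))=0$ by purity. So all four terms on the left of \eqref{euler} vanish. They then vanish for every direct summand $A'$ of $\ad r$, and therefore $\delta(A')=0$.

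The map $\fs\to\ad r$ is $\Gamma_{F^+}$-equivariant, and $\ad r$ is semisimple. So its image $\fs_r$ is a direct summand. A root of $\fs_r$ is the quotient of two different weights of $r$, so it does not vanish on any Hodge--Tate cocharacter. The equation $\delta(\fs_r)=0$ therefore reads
\[
\sum_{v\mid\infty}\dim\fs_r^{c_v}=[F^+:\QQ]\cdot\tfrac12(\dim\fs_r-\rk\fs_r).
\]
By \eqref{cartan}, every $c_v$ is split on $\fs_r$. Every complex conjugation of $\Gamma_\QQ$ lies in $\Gamma_{F^+}$ and is conjugate there to some $c_v$. Finally, identify $\fs_r$ with the ideal complementary to the kernel of $\fs\to\ad r$. Each simple ideal of $\fs$ has a $\Gamma_\QQ$-conjugate contained in some $\fs_r$. The theorem follows.
\end{proof}

The next lemma keeps the whole argument within CM fields. Its use of infinity types is in the spirit of [PT, Lemma 1.2].

\begin{lem}\label{inner}
The group $\Gamma_L$ acts on $H^\circ_{\Ql}$ by inner automorphisms.
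\end{lem}

\begin{proof}
By Theorem \ref{odd}, every complex conjugation acts on the Dynkin diagram of $\fs$ by the opposition involution. This involution commutes with all diagram automorphisms. So the field cut out by $\Gamma_\QQ\to\operatorname{Out}(\fs)$ is a CM subfield of $L_1$, and $\Gamma_L$ acts on $\fs$ by inner automorphisms.

A character of $H^\circ_{\Ql}$ gives a Hodge--Tate character of $\Gamma_{L_1}$, that is, an algebraic Hecke character. Since $H^\circ$ is connected, it is determined by the infinity type. By Weil's theorem an infinity type is inflated from the maximal CM subfield $L$. So $\Gamma_L$ also fixes every character of $H^\circ_{\Ql}$.
\end{proof}

\section{The interior cohomology}

We keep $\ell$ as in \S3, prime to $|\pi_0(Z)|$. All algebraic groups are now taken over $\Ql$. Let $W$ be an irreducible subquotient of $H^j_![\pi]$ and $U$ an irreducible constituent of $W|\Gamma_L$. It is unramified almost everywhere, and it is de Rham by [DLLZ]. Put $m=\dim U$.

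Let $\tilde H$ be the Zariski closure of $\Gamma_L$ in $\GL(U)\times H$. It is a reductive group, possibly disconnected. The $R_\sigma$ are representations of its image in $H$.

\begin{lem}\label{pattern}
Let $Q\subset\tilde H$ be a closed diagonalizable subgroup with cyclic component group, and let $y_1,\dots,y_m$ be its characters on $U$. There are a homomorphism $x:Q\to D$ with $x_\sigma\cong R_\sigma|Q$ for all $\sigma$, and elements $\nu_1,\dots,\nu_m$ of one $\mu$-orbit, such that
\begin{equation}\label{ratio}
y_a/y_b=(\nu_a-\nu_b)\circ x\qquad(1\le a,b\le m).
\end{equation}
\end{lem}

\begin{proof}
For each choice of $\nu_1,\dots,\nu_m$ in one $\mu$-orbit, the equations \eqref{ratio} define a closed subgroup of $\mathbb G_m^m\times D$. Let $Y$ be the union of these finitely many subgroups. The map from $\mathbb G_m^m\times D$ to tuples of characteristic polynomials of invertible matrices is finite. So the image of $Y$ is closed.

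By Proposition \ref{standard}(i) and Lemma \ref{congruence}, this image contains the tuple of characteristic polynomials of $\Fr_v$ on $U$ and the $R_\sigma$, for a set of places $v$ of $L$ of density one. By Chebotarev's theorem it contains the tuple of every element of $\tilde H$.

In characteristic zero, $Q$ has an element $g$ that generates a Zariski dense subgroup. Choose bases of $Q$-eigenvectors in $U$ and in the $R_\sigma$. Order them so that the diagonal entries of $g$ form a point of $Y$. One of the subgroups that make up $Y$ contains this point, and so it contains the image of $Q$.
\end{proof}

\begin{prop}\label{minuscule}
\begin{itemize}
\item[(i)] The kernel of $\tilde H\to H$ acts on $U$ by scalars. In particular $\fs$ is the derived Lie algebra of $\tilde H^\circ$ and acts on $U$.
\item[(ii)] $U$ is strongly irreducible. As an $\fs$-module it is irreducible and minuscule.
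\item[(iii)] We have $m\le|\Omega|$. For each $\tau:L\to\Ql$, the $\tau$-Hodge--Tate numbers of $U$ are distinct, and their differences are bounded in terms of $\lambda$ alone.
\end{itemize}
\end{prop}

Here minuscule means that the weights form one Weyl orbit. They then have multiplicity one.

\begin{proof}
Let $N$ be the kernel in (i). If $g\in N$ is semisimple, apply Lemma \ref{pattern} to the closed subgroup it generates. Then $x$ is trivial, so $g$ is scalar. The group $N$ is reductive, and we have just seen that a maximal torus of $N^\circ$ is central. So $N^\circ$ is a torus, and every element of $N$ is semisimple. This proves (i).

Let $T$ be a maximal torus of $\tilde H^\circ$. For each $\tau$, the Hodge--Tate grading defines a conjugacy class of cocharacters of $\tilde H$. Choose a representative $h_\tau$ in $T$. Whenever Lemma \ref{pattern} is applied to a group $Q\supset T$, Proposition \ref{standard}(ii) shows that the image $\zeta_\tau$ of $x\circ h_\tau$ has type $\lambda$. By \eqref{ratio},
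\begin{equation}\label{HT}
\langle y_a,h_\tau\rangle-\langle y_b,h_\tau\rangle=\langle\zeta_\tau,\nu_a-\nu_b\rangle .
\end{equation}

By Lemma \ref{inner}, each component of $\tilde H$ contains an element $z$ whose image centralizes $H^\circ$. By (i), $g\mapsto[z,g]$ is a homomorphism from $\tilde H^\circ$ to the scalars of determinant one. It is trivial by connectedness, so $z$ centralizes $\tilde H^\circ$. A power of $z$ then lies in the centre of $\tilde H^\circ$, hence in $T$. Thus Lemma \ref{pattern} applies to $Q=\langle z\rangle T$.

If $y_a$ and $y_b$ agree on $T$, then $\nu_a=\nu_b$ by \eqref{HT} and (2.a). Hence $y_a(z)=y_b(z)$ by \eqref{ratio}. So $z$ is scalar on each weight space of $T$, and it preserves every $\tilde H^\circ$-stable subspace of $U$. It follows that $U$ is irreducible under $\tilde H^\circ$. It is therefore strongly irreducible, and irreducible under $\fs$.

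Now take $Q=T$. If $U$ were not minuscule, some root string would contain three consecutive weights. There would be distinct $y_a,y_b,y_e$ with $y_ay_b=y_e^2$. Then \eqref{HT} gives
\[
\langle\zeta_\tau,\nu_a+\nu_b-2\nu_e\rangle=0 .
\]
By (2.a) we get $\nu_a=\nu_e$, and so $y_a=y_e$, a contradiction. This proves (ii).

The $y_a$ are consequently distinct. By \eqref{ratio} so are the $\nu_a$. Now (iii) follows from \eqref{HT} and (2.a).
\end{proof}

\begin{lem}\label{polar}
The representation $U$ of $\Gamma_L$ is totally odd polarizable.
\end{lem}

\begin{proof}
Let $c$ be a complex conjugation and $\theta=\phi(c)$. By Theorem \ref{odd}, $\theta$ is $-1$ on a Cartan subalgebra $\mathfrak t$. So it carries the $\fs$-module $U$ to its dual. There is thus a nondegenerate form $B_c$, unique up to a scalar, with
\begin{equation}\label{form}
B_c(Yu,u')+B_c(u,\theta(Y)u')=0\qquad(Y\in\fs).
\end{equation}
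Taking $Y\in\mathfrak t$ shows that different weight spaces are orthogonal. The weight spaces are lines, so $B_c$ is symmetric.

For $\gamma\in\Gamma_L$, the form $B_c(\gamma u,c\gamma c\,u')$ also satisfies \eqref{form}. Hence
\[
B_c(\gamma u,c\gamma c\,u')=\chi(\gamma)B_c(u,u')
\]
for a continuous character $\chi$. By symmetry $\chi(c\gamma c)=\chi(\gamma)$. So $\chi$ extends to $\Gamma_{L^+}$ with $\chi(c)=-1$, and $(U,\chi)$ is polarized.

The pairing attached to another complex conjugation $c'$ is $B_c(u,cc'u')$. It satisfies \eqref{form} with $\phi(c')$ in place of $\theta$. It is therefore a multiple of $B_{c'}$ and is symmetric too. This is total oddness.
\end{proof}

\begin{thm}\label{interior}
For $\ell$ in a thick set and every $\iota$, each irreducible subquotient of $H^j_!$ is potentially automorphic.
\end{thm}

\begin{proof}
There are finitely many $\pi$, so it suffices to treat $W$ and $U$ as above. We use [BLGGT, Theorem 4.5.1] in the following form. Let $L$ be an imaginary CM field, Galois over $\QQ$, with $\zeta_\ell\notin L$. Let $U$ be a totally odd polarizable representation of $\Gamma_L$, unramified almost everywhere, with $\ell\ge2(\dim U+1)$. Suppose that:
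\begin{itemize}
\item[(1)] above $\ell$, $U$ is potentially diagonalizable with distinct Hodge--Tate numbers;
\item[(2)] the reduction $\overline U$ is irreducible on $\Gamma_{L(\zeta_\ell)}$.
\end{itemize}
Then there are a CM field $L'\supset L$, Galois over $\QQ$, and $\Pi\in\cA(L')$ with $U|\Gamma_{L'}\cong r_\iota(\Pi)$.

By Proposition \ref{minuscule}(iii), after discarding finitely many $\ell$ we have $\ell\ge2(m+1)$, and the Hodge--Tate numbers at each $\tau$ differ by at most $\ell-2$. In view of (3.a) and Lemma \ref{polar}, it remains to check (1) and (2).

Let $v\mid\ell$. By Proposition \ref{minuscule}(i), $\End(U)$ lies in the tensor category generated by $\cR_\ell|\Gamma_L$, so it is crystalline at $v$. Hence the Weil--Deligne representation of $U$ at $v$ has zero monodromy operator, and inertia acts on it by a scalar character. This character extends to a character of finite order of $\Gamma_{L_v}$. After a twist by its inverse, $U|\Gamma_{L_v}$ is crystalline. Since $L_v/\QQ_\ell$ is unramified, [BLGGT, Lemma 1.4.3] shows that this twist is potentially diagonalizable. A twist of finite order does not affect that property. This proves (1).

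Let $\varrho$ be the representation on $U$ of the generic fibre of $\mathscr H$ that integrates the action of $\fs$. By (3.c), every element of $\varrho(\mathscr H(\ZZ_\ell))$ is a scalar multiple of an element in the image of $\Gamma_{L_1}$. Commutators in $\Gamma_{L_1}$ fix $\zeta_\ell$. So the image of $\Gamma_{L(\zeta_\ell)}$ contains $\varrho(\Delta)$, where $\Delta$ is the commutator subgroup of $\mathscr H(\ZZ_\ell)$. As $\ell\ge5$, the group $\mathscr H(\FF_\ell)$ is perfect, and $\Delta$ maps onto it.

The reduction of $\varrho$ has a single Weyl orbit of weights, each of multiplicity one. It is thus an irreducible representation of $\mathscr H_{\overline\FF_\ell}$ with restricted highest weight. By Steinberg's theorem [St, \S13] it remains irreducible on $\mathscr H(\FF_\ell)$. This proves (2).

So $U|\Gamma_{L'}\cong r_\iota(\Pi)$. By Clifford theory, $W|\Gamma_{L'}$ is a sum of $\Gamma_E$-conjugates of this strongly irreducible representation. They belong to conjugates of $\Pi$.
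\end{proof}

\section{The boundary and the zeta function}

\begin{lem}\label{brauer}
If $W$ is potentially automorphic, then
\[
[W]=\sum n_i\,[\Ind_{\Gamma_{E_i}}^{\Gamma_E}r_\iota(\Pi_i)]
\]
with CM fields $E_i\supset E$, representations $\Pi_i\in\cA(E_i)$ and integers $n_i$. The complete $L$-function of any virtual representation of this form is $\prod L(s,\Pi_i)^{n_i}$. It is meromorphic and satisfies the functional equation.
\end{lem}

\begin{proof}
Let $L'$ be as in the definition. By Brauer's theorem for $\Gal(L'/E)$ and the projection formula, $[W]$ is an integral combination of representations induced from irreducible representations $W'$ of groups $\Gamma_{E'}$. Here $\Gal(L'/E')$ is nilpotent, and $W'|\Gamma_{L'}$ is a summand of $W|\Gamma_{L'}$. Enlarging $E'$, we may assume that $W'$ is not induced from a proper subgroup containing $\Gamma_{L'}$.

Choose a chain of normal subgroups of $\Gamma_{E'}$ that descends to $\Gamma_{L'}$ with steps of prime index. By Clifford theory, $W'$ is isotypic on each of them. The restriction of an irreducible representation to a normal subgroup of prime index is multiplicity free. Descending the chain, we find that $W'|\Gamma_{L'}$ is irreducible. It is therefore a strongly irreducible $r_\iota(\Pi)$.

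Fix a complex conjugation $c$. Let $\Gamma_{E'}$ act on the bilinear forms on $W'$ by $B\mapsto B(\gamma\,\cdot\,,c\gamma c\,\cdot\,)$. The eigenvectors of $\Gamma_{L'}$ span a line: one exists because $\Pi$ is polarizable, and it is unique by strong irreducibility. This line is stable under $\Gamma_{E'}$. So $W'$ is polarizable, as in Lemma \ref{polar} if $E'$ is imaginary, and by means of $B(\,\cdot\,,c\,\cdot\,)$ if $E'$ is totally real. By soluble descent ([BLGGT, Lemma 2.2.2], [BLGHT, Lemmas 1.4, 1.5]), $W'=r_\iota(\Pi')$ with $\Pi'\in\cA(E')$. This gives the formula.

Local factors are additive in direct sums and compatible with induction. Those of $r_\iota(\Pi_i)$ are those of $\Pi_i$. At finite places this is local--global compatibility. At infinite places it follows from the formula for the Hodge--Tate numbers and, at real places, from the trace of complex conjugation computed in [CLH]. The last assertion is now the theorem of Godement and Jacquet.
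\end{proof}

\begin{proof}[Proof of Theorem \ref{pot}]
By Lemma \ref{brauer} it suffices to prove potential automorphy for $\ell$ in a thick set. We argue by induction on $d$. If $d=0$, then $G$ is a torus, and the constituents are algebraic Hecke characters by the reciprocity law.

Let $d>0$. Let $f:S\to S^*$ be the Baily--Borel compactification, with boundary $\partial$. There is an exact sequence
\[
H^{j-1}(\partial_{\overline\QQ},Rf_*V_\xi)\to H^j_c(S_{\overline\QQ},V_\xi)\to H^j_!\to0 .
\]
Theorem \ref{interior} handles the last term. A constituent of the first occurs in the compactly supported cohomology of some $R^bf_*V_\xi$ on a boundary stratum.

We use Pink's theorem [P2, Theorem 5.3.1]. A stratum is the quotient by a finite group of a Shimura variety $S_1=\Sh_{K_1}(G_1,X_1)$ of smaller dimension, with reflex field $E$. The group $G_1$ satisfies (1.a) and is normal in the Levi quotient of a parabolic subgroup of $G$, with nilpotent radical $\mathfrak n$. The pullback of $R^bf_*V_\xi$ to $S_1$ is a sum of sheaves $V_{\xi_1}$, where $\xi_1$ occurs in $H^*(\mathfrak n,\xi)$. So the constituent occurs in some $H^*_c(S_{1,\overline\QQ},V_{\xi_1})$. There are finitely many pairs $(S_1,\xi_1)$, and they do not depend on $\iota$. We check that the induction hypothesis applies to them.

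First, $\xi_1$ is generic. By Kostant's theorem its highest weight $\lambda_1$ satisfies
\[
\langle\lambda_1+\rho_1,\beta\rangle=\langle w(\lambda+\rho),\beta\rangle
\]
on the coroot lattice of $G_1$, for some $w$ in the Weyl group of $G$. This gives the second condition of Definition \ref{generic}. It also gives the first, because $|\langle\lambda+\rho,\alpha^\vee\rangle|\ge2$ for every root $\alpha$.

Next, a simple factor of $G_{1,\rm ad}$ is a factor of $G_{\rm ad}$, or has type $A$ or $C$, or has type $D^{\mathbb H}$. In the last case it comes from a subgroup $\mathrm{SO}^*(2m-4t)\subset\mathrm{SO}^*(2m)$ of a factor of $C$. Types $A$ and $C$ impose no condition in (1.b), since $C_{k,\rm der}$ is then simply connected. Thus $G_1$ satisfies (1.b), and the datum is of abelian type by [De, 2.3.10].

Finally, Pink allows $X_1$ to be a finite cover of a conjugacy class $X_1'$. Then $(G_1,X_1)$ embeds in the product of $(G_1,X_1')$ with a datum for the torus $G_{1,\rm ab}$ [P1, 2.11]. After shrinking $K_1$, the variety $S_1$ is open and closed in the product of a Shimura variety for $(G_1,X_1')$ with a finite scheme on which $\Gamma_E$ acts through an abelian quotient. This only twists the constituents by characters of finite order, which preserves potential automorphy.

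The induction is complete, because a finite intersection of thick sets is thick.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose one $\iota_0$ as in Theorem \ref{pot}. Lemma \ref{brauer} gives $E_i$, $\Pi_i$ and $n_i$ such that the asserted formula holds for $e_{\iota_0}$.

For almost all $v$, the point counting formula for data of abelian type [KSZ] expresses $\iota\operatorname{tr}(\Fr_v^m\mid e_\iota)$, for all large $m$, through orbital integrals and the character of $\xi$. This expression does not involve $\iota$. The Frobenius traces of $\Ind r_\iota(\Pi_i)$, transported by $\iota$, do not involve it either. By Chebotarev's theorem the formula holds for every $\iota$. The statements on $Z(s)$ follow from Lemma \ref{brauer} and Poincar\'e duality.

Only finitely many irreducible Hecke modules occur in the cohomology. Choose an element of the Hecke algebra with trace $1$ on a given one and trace $0$ on the others. It is the unit element at almost all primes, and the formula of [KSZ] also computes the trace of its product with $\Fr_v^m$. The same argument then applies to the multiplicity space.
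\end{proof}

\section{Two examples}

The first example is the moduli space $\mathcal A_{g,N}$ of principally polarized abelian varieties of dimension $g$ with full level $N\ge3$. Write the restriction of $\lambda$ to $\mathrm{Sp}_{2g}$ as $(\lambda_1,\dots,\lambda_g)$, and put $a_i=\lambda_i+g+1-i$. The only $\mu$-orbit is $\{\pm\frac12\}^g$. So the conditions used in \S\S2--4 are
\[
\lambda_1>\dots>\lambda_g>0,\qquad\sum_i\epsilon_ia_i\ne0\quad\text{for }0\ne\epsilon\in\{0,\pm1,\pm2\}^g .
\]
For a boundary stratum, the $a_i$ are replaced by a subset, so the conditions are inherited. Theorems \ref{main} and \ref{pot} therefore hold under these conditions, for all $g$ and $N$. One may take, for instance, $a_i=2\cdot3^{g-i}$. No condition is placed on the local components of the Siegel modular forms that contribute.

The second example is the Hilbert modular variety of a totally real field $F$ of degree $d$. Here $G$ is the subgroup of $\Res_{F/\QQ}\GL_2$ of elements with rational determinant. The boundary data are tori. For the sheaf corresponding to forms of weight $(k_1,\dots,k_d)$, both theorems hold as soon as
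\[
k_i\ge3,\qquad\sum_i\epsilon_i(k_i-1)\ne0\quad\text{for }0\ne\epsilon\in\{0,\pm1,\pm2\}^d .
\]

This example also shows the limit of the method. For the constant sheaf all $k_i$ equal $2$. By [BL], the semisimplified interior cohomology then contains, up to twist, the tensor inductions of the Galois representations of Hilbert cusp forms. In such a representation the Hodge--Tate number $j$ has multiplicity $\binom dj$. If $d\ge2$ and the representation is strongly irreducible, it is not of the form $r_\iota(\Pi)$ over any CM field. Theorem \ref{pot} thus requires some hypothesis on the weight. The continuation of the zeta function with constant coefficients, for large $d$, needs a different idea.

\end{document}
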